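# Support varieties of simple modules for algebraic groups in all characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple, simply connected algebraic group in characteristic $p>0$. We determine the support variety of every simple $G$-module over the first Frobenius kernel, for every $p$. Unless $p$ is the ratio of two squared root lengths, $L(\lambda)$ has the same support variety as the Weyl module $\Delta(\lambda)$. This variety is the asymptotic cone of the semisimple orbit attached to $\lambda+\rho$ modulo $p$. For general weights, the equality with the Weyl module's support was known only under Lusztig's character formula. Our proof uses no character formula for $L(\lambda)$. It also gives the support varieties of all cohomology groups of line bundles on $G/B$ for these primes. For the remaining primes we give a modified formula.

## 1. Introduction

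### 1.1. The problem

Let $k$ be algebraically closed of characteristic $p>0$. Let $G$ be a simple, simply connected algebraic group over $k$, with Lie algebra $\mathfrak g$ and Coxeter number $h$. All $G$-modules are finite-dimensional.

For $0\ne e\in\mathfrak g$ with $e^{[p]}=0$, the $G$-modules that are free over $k[e]/(e^p)$ form a thick tensor ideal $\mathcal I_e$. The *support variety* of $M$ records which of these ideals do not contain $M$:
$$V(M)=\{0\}\cup\{e\ne0 : e^{[p]}=0,\ M\notin\mathcal I_e\}.$$
It is a closed $G$-stable cone, homeomorphic to the cohomological support variety over the Frobenius kernel $G_1$. Its dimension is the complexity of $M$ over $G_1$. We have $V(M\otimes N)=V(M)\cap V(N)$. In a short exact sequence, the support of each term lies in the union of the supports of the other two. See [FP, SFB].

Gruber's theory of generic direct summands [Gr1, Gr2] studies tensor products modulo an ideal of *singular* modules. For $p>h$, this ideal is $\mathcal I_e$ with $e$ regular nilpotent [BFRSW]. The theory starts from the fact that $L(\lambda)$ lies outside this ideal exactly when $\lambda$ is $p$-regular. It discards every tensor product with a $p$-singular simple factor, and it does not apply when $p<h$.

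To go further, one needs to know which ideals $\mathcal I_e$ contain a given simple module. This is the long-standing problem of computing $V(L(\lambda))$, which we solve here.

### 1.2. Notation and known results

Fix a maximal torus $T$, with weight lattice $X$, roots $\Phi\supset\Phi^+$, Weyl group $W$ and dominant weights $X^+$. Let $\rho$ be the half sum of the positive roots and $B$ the negative Borel subgroup. Write $L(\lambda)$, $\Delta(\lambda)$ and $\nabla(\lambda)$ for the simple, Weyl and dual Weyl modules. Weights are *linked* if they lie in the same orbit of the dot action of $W\ltimes p\mathbb Z\Phi$. Put
$$\Phi_\lambda=\{\alpha\in\Phi:\langle\lambda+\rho,\alpha^\vee\rangle\in p\mathbb Z\}.$$

Normalize the invariant inner product so that short roots have $(\alpha,\alpha)=2$, and set $d_\alpha=(\alpha,\alpha)/2$. Then $(\mu,\alpha)=d_\alpha\langle\mu,\alpha^\vee\rangle\in\mathbb Z$ for $\mu\in X$. Call $p$ *special* if $p=d_\alpha$ for some root $\alpha$. This means $p=2$ in types $B_n,C_n,F_4$, or $p=3$ in type $G_2$. Good primes are not special.

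For good $p$, the next theorem was conjectured by Jantzen, who proved it in type $A$ [Ja1]. It is due to Nakano, Parshall and Vella [NPV, Theorem 6.2.1] for good $p$. For bad $p$ it comes from the case-by-case computation of the University of Georgia VIGRE Algebra Group [UGA].

**Theorem 0** ([NPV, UGA]). *For $\lambda\in X^+$, the variety $V(\nabla(\lambda))$ is irreducible, has dimension $|\Phi|-|\Phi_\lambda|$, and depends only on the linkage class of $\lambda$. If $p$ is good, then $\Phi_\lambda$ is $W$-conjugate to the root system spanned by a set $J$ of simple roots, and $V(\nabla(\lambda))=G\cdot\mathfrak u_J$. Here $\mathfrak u_J$ is the nilradical of the corresponding parabolic subalgebra.*

The composition factors of $\nabla(\mu)/L(\mu)$ have highest weights below $\mu$ and linked to $\mu$. Induction therefore gives the known upper bound
$$V(M)\subseteq V(\nabla(\lambda))\quad\text{if all composition factors of $M$ have highest weight linked to }\lambda.\tag{1}$$

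The difficulty is the lower bound. To my knowledge, the best previous general results are the following.

* Drupieski, Nakano and Parshall [DNP, Theorem 4.1] proved $V(L(\lambda))=G\cdot\mathfrak u_J$ for $p>h$, assuming Lusztig's character formula for all restricted weights. In general that formula is known only above an enormous bound on $p$ [Fi]. For $SL_n$ it fails for some primes exponentially large in $n$ [Wi].
* For $p>h$ and $p$-regular $\lambda$, the results of [Gr1, Lemma 3.3] and [BFRSW] together show that $V(L(\lambda))$ is the whole nilpotent cone.
* Hardesty [Ha] computed the supports of the modules $H^i(G/B,\mathcal L(\mu))$ for $SL_3$, and left general $G$ open.

### 1.3. New results

**Theorem A.** *Suppose that $p$ is not special. Then for every $\lambda\in X^+$,*
$$V(L(\lambda))=V(\nabla(\lambda)).$$
*In particular, $L(\lambda)$ has complexity $|\Phi|-|\Phi_\lambda|$ over $G_1$, and $V(L(\lambda))=G\cdot\mathfrak u_J$ for every good prime.*

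We also obtain a uniform description of this variety as an asymptotic cone, in equation (4) below. Theorem A is a case of the following statement.

**Theorem B.** *Suppose that $p$ is not special, and let $\lambda\in X^+$. Let $N$ be either*

1. *a $G$-module with $\operatorname{End}_G(N)=k$ that has $L(\lambda)$ as a composition factor, such as $L(\lambda)$, $\Delta(\lambda)$ or $\nabla(\lambda)$; or*
2. *a cohomology group $H^i(G/B,\mathcal L(\mu))$, with $\mu\in X$ linked to $\lambda$.*

*Then every nonzero subquotient $M$ of $N$ satisfies $V(M)=V(\nabla(\lambda))$.*

Theorem A fails for special primes. For $Sp_4$ and $p=2$, a long root vector acts freely on the $4$-dimensional module $L(\varpi_2)$, but not on the $5$-dimensional module $\nabla(\varpi_2)$.

For special $p$, let $\tau:G\to G'$ be the special isogeny onto the simply connected group with the dual root system. The simple root $\alpha_i'$ of $G'$ is short exactly when $\alpha_i$ is long, and for these $i$ the fundamental weights satisfy $\tau^*\varpi_i'=\varpi_i$.

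**Theorem C.** *Suppose that $p$ is special. Write $\lambda\in X^+$ as $\sum a_i\varpi_i+p\nu$ with $0\le a_i<p$ and $\nu\in X^+$. Put*
$$\lambda_s=\sum_{\alpha_i\ \mathrm{short}}a_i\varpi_i,\qquad \lambda'=\sum_{\alpha_i\ \mathrm{long}}a_i\varpi_i'.$$
*Then*
$$V(L(\lambda))=V(\nabla(\lambda_s))\cap(d\tau)^{-1}\,V(\nabla_{G'}(\lambda')).$$

Theorems 0, A and C determine the support varieties of all simple modules in all characteristics.

### 1.4. Method

Support varieties can be detected by projective dimension over hypersurface rings. This idea is due to Avramov and Avramov–Buchweitz [Av, AB]. Negron and Pevtsova developed it for Hopf algebras [NP]; see also [Co]. For $G_1$, the relevant rings are $U(\mathfrak g)/(e^p-e^{[p]})$.

The new step is to enlarge this family using a Casimir element $\Omega$, normalized to annihilate the module. We consider the central elements
$$\eta^p-\eta^{[p]}+t^p\,\Omega .$$
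For $t=1$ and one particular *semisimple* element $\eta$, the highest weight space alone forces infinite projective dimension. Infinite projective dimension is a closed condition, stable under conjugation and scaling. Letting $t\to0$ puts the whole asymptotic cone of the orbit of $\eta$ inside the support variety. Asymptotic cones of orbits go back to Borho and Kraft [BK].

## 2. Three lemmas on hypersurfaces

Let $\mathfrak l$ be a finite-dimensional restricted Lie algebra and let $U=U(\mathfrak l)$. Define $V(M)\subseteq\mathfrak l$ for restricted modules as above.

The map $\zeta(\eta)=\eta^p-\eta^{[p]}$ is additive and injective, satisfies $\zeta(t\eta)=t^p\zeta(\eta)$, and takes values in the centre of $U$. The algebra $U$ is a domain, finite over the polynomial algebra generated by $\zeta(\mathfrak l)$.

Throughout this section, $M$ is a nonzero finite-dimensional restricted module. If $x\ne0$ is central and $xM=0$, write $\operatorname{pd}_xM$ for the projective dimension of $M$ over $U/xU$. The first two lemmas are versions of standard facts.

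**Lemma 2.1.** *Let $E\supseteq\zeta(\mathfrak l)$ be a finite-dimensional space of central elements annihilating $M$. Then $\{x\in E\smallsetminus\{0\}:\operatorname{pd}_xM<\infty\}$ is Zariski open in $E$.*

*Proof.* Let $N$ be the direct sum of the simple $U$-modules annihilated by $E$, one from each isomorphism class. They are restricted, so $N$ is finite-dimensional. We claim that for $0\ne x\in E$,
$$\operatorname{pd}_xM\le d\iff \operatorname{Ext}^{d+1}_{U/xU}(M,N)=0.$$

The algebra $U/xU$ is finite over a central Noetherian subring. Hence $\operatorname{pd}_xM\le d$ if and only if $\operatorname{Ext}^{d+1}_{U/xU}(M,D)=0$ for every simple module $D$. To see this, complete at each maximal ideal of the subring and take a minimal projective resolution. If $ED\neq0$, some central element annihilates $M$ and is invertible on $D$, so all these Ext groups vanish. This proves the claim.

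Let $R=k[E]$, and let $\mathbf x\in E\otimes E^*\subset U\otimes R$ be the tautological element. Set $A=(U\otimes R)/(\mathbf x)$. The sequence
$$0\to U\otimes R\xrightarrow{\ \mathbf x\ }U\otimes R\to A\to0$$
is an $R$-free resolution of $A$. Let $k_x$ be the residue field of $R$ at $x\ne0$. Since $U$ is a domain, we get $\operatorname{Tor}^R_{>0}(A,k_x)=0$ and $A\otimes_Rk_x=U/xU$.

Choose a resolution $F_\bullet$ of $M\otimes R$ by finitely generated free $A$-modules. Then $F_\bullet\otimes_Rk_x$ computes $\operatorname{Tor}^R_*(M\otimes R,k_x)$, so it is a free resolution of $M$ over $U/xU$.

Thus $\operatorname{Hom}_A(F_\bullet,N\otimes R)$ is a complex of finite free $R$-modules whose fibre at $x\ne0$ computes $\operatorname{Ext}^*_{U/xU}(M,N)$. Exactness of the fibre in degree $d+1$ is an open condition. Take the union over $d$. ∎

**Lemma 2.2.** *If $e\in\mathfrak l\smallsetminus V(M)$, then $\operatorname{pd}_{\zeta(e)}M<\infty$.*

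*Proof.* Let $\mathfrak a$ be the abelian restricted subalgebra spanned by $e,e^{[p]},e^{[p]^2},\dots$. Put $x=\zeta(e)$ and $C=U(\mathfrak a)/(x)$.

The relative Chevalley–Eilenberg complex $U\otimes_{U(\mathfrak a)}\Lambda^\bullet(\mathfrak l/\mathfrak a)$ is a finite resolution of $k$. This holds in every characteristic, because its associated graded complex for the PBW filtration is the Koszul complex of $\mathfrak l/\mathfrak a$. Tensoring with $M$ and applying the tensor identity gives a finite resolution of $M$ with terms
$$U\otimes_{U(\mathfrak a)}N_i,\qquad N_i=\Lambda^i(\mathfrak l/\mathfrak a)\otimes M .$$

Each $N_i$ is restricted, so it is a $C$-module. The functor $U\otimes_{U(\mathfrak a)}-$ is exact and takes $C$ to $U/xU$. It therefore suffices to show that each $N_i$ has finite projective dimension over $C$.

If $e^{[p]}\ne0$, the polynomial $x=e^p-e^{[p]}$ has constant nonzero differential. Then $C$ is smooth and has finite global dimension.

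If $e^{[p]}=0$, then $C=k[e]/(e^p)$ and $M$ is free over $C$. Since $C$ is a Hopf algebra, $N_i$ is free as well. ∎

The third lemma supplies infinite projective dimension. Suppose that $\mathfrak l$ is $\mathbb Z$-graded, and write $\mathfrak l=\mathfrak l_-\oplus\mathfrak l_0\oplus\mathfrak l_+$ according to the sign of the degree. By PBW, each $x\in U$ of degree zero has a unique expression
$$x=x_0+x',\qquad x_0\in U(\mathfrak l_0),\quad x'\in\mathfrak l_-U.$$

**Lemma 2.3.** *Let $M$ be graded, with highest nonzero component $M_n$. Let $x$ be central of degree zero, with $xM=0$. Suppose there are an abelian subalgebra $\mathfrak a\subseteq\mathfrak l_0$ and a maximal ideal $\mathfrak m$ of the polynomial ring $S=U(\mathfrak a)$ such that*

* *$S/\mathfrak m$ is a direct summand of the $S$-module $M_n$, and*
* *$0\ne x_0\in\mathfrak m^2$.*

*Then $\operatorname{pd}_xM=\infty$.*

*Proof.* Consider the graded $(S,U)$-bimodule
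$$P=U/\mathfrak l_-U=k\otimes_{U(\mathfrak l_-)}U.$$
By PBW, each graded component of $P$ is free over $S$. For $u\in U$ we have $ux=xu\equiv x_0u$ modulo $\mathfrak l_-U$. So right multiplication by $x$ on $P$ equals left multiplication by $x_0$, which is injective. It follows that $\operatorname{Tor}^U_{>0}(P,U/xU)=0$, and that the graded components of $P\otimes_UU/xU=P/x_0P$ are free over $S/(x_0)$.

Suppose that $\operatorname{pd}_xM<\infty$. Truncating a graded free resolution gives a finite resolution $Q_\bullet\to M$ by graded direct summands of graded free $U/xU$-modules. By the previous paragraph, $(P\otimes_UQ_\bullet)_n$ is a bounded complex of projective $S/(x_0)$-modules. Its homology is the degree $n$ part of
$$\operatorname{Tor}^U_*(P,M)=H_*(\mathfrak l_-,M).$$

For $i>0$, the space $\Lambda^i\mathfrak l_-\otimes M$ lies in degrees less than $n$. So this homology is $M_n$, concentrated in homological degree zero. Therefore $M_n$, and hence $S/\mathfrak m$, has finite projective dimension over $S/(x_0)$.

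By the Auslander–Buchsbaum–Serre theorem, the local ring $(S/(x_0))_{\mathfrak m}$ is regular. But $0\ne x_0\in\mathfrak m^2$, so it has dimension $\dim\mathfrak a-1$ and embedding dimension $\dim\mathfrak a$. This is a contradiction. ∎

## 3. An integral Casimir element

The usual Casimir element has denominators. We remove them by enlarging the torus.

Let $T_{\rm ad}$ be the adjoint torus, with character group $\mathbb Z\Phi$. Put
$$\hat G=G\rtimes T_{\rm ad},\qquad \hat T=T\times T_{\rm ad},$$
with Lie algebras $\hat{\mathfrak g}$ and $\hat{\mathfrak t}$. All of these have standard forms over $\mathbb Z$. Write characters of $\hat T$ as $[\mu;\gamma]\in\hat X=X\oplus\mathbb Z\Phi$. The Chevalley basis vector $e_\alpha$ has weight $\hat\alpha=[\alpha;\alpha]$.

The toral algebra $\mathfrak t_{\rm ad}=\hat{\mathfrak g}/\mathfrak g$ has no nonzero element with $e^{[p]}=0$. Hence a $\hat G$-module has the same support variety over $\hat{\mathfrak g}$ as over $\mathfrak g$.

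Identify $U(\hat{\mathfrak t}_{\mathbb Z})$ with the polynomials on $\hat X$ having integer coefficients. It contains
$$q[\mu;\gamma]=(\mu,\gamma)-\tfrac12(\gamma,\gamma),\qquad \ell[\mu;\gamma]=(\rho,\gamma).$$
Define
$$\Omega=q+\ell+\sum_{\alpha>0}d_\alpha\,e_{-\alpha}e_\alpha\ \in\ U(\hat{\mathfrak g}_{\mathbb Z}),$$
and use the same letter for its image in $U(\hat{\mathfrak g})$.

**Lemma 3.1.** *The element $\Omega$ is central and $\hat G$-invariant.*

*Proof.* Put $c(\mu)=\frac12(\mu,\mu)+(\mu,\rho)$. Then
$$(q+\ell)[\mu;\gamma]=c(\mu)-c(\mu-\gamma).$$
Over $\mathbb C$, the element $c(\mu)+\sum_{\alpha>0} d_\alpha e_{-\alpha}e_\alpha$ is half the usual Casimir element of $\mathfrak g_{\mathbb C}$. Linear functions of $\mu-\gamma$ vanish on all the roots $\hat\alpha$, so they lie in the centre of $\hat{\mathfrak g}_{\mathbb C}$.

Thus $\Omega$ is central in $U(\hat{\mathfrak g}_{\mathbb C})$ and fixed by the connected group $\hat G_{\mathbb C}$. Both $U(\hat{\mathfrak g}_{\mathbb Z})$ and $\mathbb Z[\hat G]$ are torsion-free. So centrality and invariance hold over $\mathbb Z$, and hence over $k$. ∎

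Let $M$ be a $G$-module whose weights lie in $\lambda+\mathbb Z\Phi$. Letting $T_{\rm ad}$ act on the weight space $M_\mu$ by $\mu-\lambda$ extends $M$ to a $\hat G$-module, denoted $M^\lambda$. On it, $\Omega$ acts by the $G$-endomorphism
$$v\longmapsto\big(c(\mu)-c(\lambda)\big)v+\sum_{\alpha>0}d_\alpha e_{-\alpha}e_\alpha v\qquad(v\in M_\mu).\tag{2}$$

We say that $M$ has *scalar Casimir* if its weights lie in one coset of $\mathbb Z\Phi$ and (2) is a scalar. Changing $\lambda$ within the coset changes (2) by a scalar, so the choice of $\lambda$ does not matter. The property passes to subquotients.

**Lemma 3.2.** *The modules $N$ in Theorem B have scalar Casimir. The highest weights of their composition factors are linked to $\lambda$.*

*Proof.* In case 1, $N$ is indecomposable, so the linkage principle applies. The endomorphism (2) is scalar by hypothesis.

In case 2, the linkage assertion is [Ja2, II.6.13]. Put $\hat B=B\rtimes T_{\rm ad}$ and $\chi=[\mu;0]$. Then $\hat G/\hat B=G/B$, and
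$$H^i(\hat G/\hat B,\mathcal L(\chi))=N^\mu.$$
Indeed, both sides restrict to $N$, and the central torus $\{(t,\bar t^{-1}):t\in T\}$ acts on both by $\mu$.

Local sections of $\mathcal L(\chi)$ are functions $f$ on open subsets of $\hat G$ with $f(gb)=\chi(b)^{-1}f(g)$ for $b\in\hat B$. Differentiating left translation makes the Čech complex of an affine cover a complex of $\hat{\mathfrak g}$-modules, whose $i$th cohomology is $N^\mu$.

Since $\Omega$ is $\hat G$-invariant, its action on functions agrees with the action of its antipode $\sigma(\Omega)$ through right translation. We have
$$\sigma(\Omega)=\sigma(q+\ell)+\sum_{\alpha>0} d_\alpha e_\alpha e_{-\alpha}.$$
Through right translation, $e_{-\alpha}$ annihilates $f$ and $\hat{\mathfrak t}$ acts on $f$ by $-d\chi$. So $\Omega$ acts on all local sections by $(q+\ell)[\mu;0]=0$. It therefore annihilates $N^\mu$. ∎

## 4. The lower bound

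For $\eta\in\hat{\mathfrak g}$, let $Y_\eta$ be the closure in $\hat{\mathfrak g}\times k$ of
$$\{(t\operatorname{Ad}(g)\eta,\ t):g\in\hat G,\ t\in k^\times\}.$$
The *asymptotic cone* of the orbit of $\eta$ is
$$\mathcal C(\eta)=\{e\in\hat{\mathfrak g}:(e,0)\in Y_\eta\}.$$

The variety $Y_\eta$ is irreducible of dimension $\dim\hat G\eta+1$. The function $t$ is nonconstant on it and vanishes at $(0,0)\in Y_\eta$. Krull's principal ideal theorem gives
$$\dim\mathcal C(\eta)=\dim\hat G\eta\ \ge\ \dim[\hat{\mathfrak g},\eta].$$

We now apply Section 2 with $\mathfrak l=\hat{\mathfrak g}$.

**Proposition 4.1.** *Let $M\ne0$ be a $\hat G$-module with $\Omega M=0$. Suppose that $x=\zeta(\eta)+\Omega$ is nonzero and $\operatorname{pd}_xM=\infty$. Then $\mathcal C(\eta)\subseteq V(M)$.*

*Proof.* Let $E=\zeta(\hat{\mathfrak g})+k\Omega$. By Lemma 2.1, the set
$$\Sigma=\{0\}\cup\{y\in E\smallsetminus\{0\}:\operatorname{pd}_yM=\infty\}$$
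is closed. It is stable under scaling. It is also $\hat G$-stable, because twisting $M$ by $\operatorname{Ad}(g)$ gives an isomorphic module.

Consider the morphism
$$\phi:\hat{\mathfrak g}\times k\to E,\qquad \phi(\theta,t)=\zeta(\theta)+t^p\Omega.$$
By Lemma 3.1,
$$\phi(t\operatorname{Ad}(g)\eta,\ t)=t^p\operatorname{Ad}(g)x\in\Sigma .$$
Hence $\phi(Y_\eta)\subseteq\Sigma$. For $0\neq e\in\mathcal C(\eta)$, this gives $0\ne\zeta(e)\in\Sigma$. By Lemma 2.2, $e\in V(M)$. ∎

For $\lambda\in X$, define $\xi_\lambda\in\mathfrak t_{\rm ad}=\operatorname{Hom}(\mathbb Z\Phi,k)$ by
$$\xi_\lambda(\gamma)=(\lambda+\rho,\gamma)\bmod p.$$
Then $\xi_\lambda^{[p]}=\xi_\lambda$, and
$$[\xi_\lambda,e_\alpha]=d_\alpha\langle\lambda+\rho,\alpha^\vee\rangle\, e_\alpha.$$

**Theorem 4.2.** *Let $p$ be arbitrary. Let $M\ne0$ have scalar Casimir, and let $\lambda$ be a weight of $M$ of maximal height. Then $\mathcal C(\xi_\lambda)\subseteq V(M)$.*

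*Proof.* Work with $M^\lambda$. By (2), $\Omega$ annihilates the weight space $M_\lambda$, so it annihilates $M^\lambda$.

Grade $\hat{\mathfrak g}$ by height, and put $M_\mu$ in degree $\operatorname{ht}(\mu-\lambda)$. Write $\xi=\xi_\lambda$. The element $x=\zeta(\xi)+\Omega$ is central of degree zero. Its component $x_0$ is the polynomial
$$f=\xi^p-\xi+q+\ell\in U(\hat{\mathfrak t}).$$

Expand $f$ at the point $[\lambda;0]$ of $\hat X\otimes k$. Since
$$(q+\ell)[\lambda+\mu;\gamma]=\xi(\gamma)+q[\mu;\gamma],$$
the linear terms cancel, and
$$f[\lambda+\mu;\gamma]=\xi(\gamma)^p+q[\mu;\gamma].\tag{3}$$
Thus $f\in\mathfrak m^2$, where $\mathfrak m$ is the maximal ideal of $[\lambda;0]$.

To see that $f\ne0$, use coordinates $\mu=\sum\mu_i\varpi_i$ and $\gamma=\sum\gamma_i\alpha_i$. If $\alpha_i$ is short, the monomial $\mu_i\gamma_i$ occurs in (3) with coefficient $1$.

The algebra $\hat{\mathfrak t}$ acts semisimply on the top graded component of $M^\lambda$, and the weight $[\lambda;0]$ occurs there. Lemma 2.3, with $\mathfrak a=\hat{\mathfrak t}$, gives $\operatorname{pd}_xM^\lambda=\infty$. Now apply Proposition 4.1. ∎

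**Proof of Theorems A and B.** Let $M$ be as in Theorem B. By Lemma 3.2 it has scalar Casimir, and the upper bound (1) applies.

Let $\mu$ be a weight of $M$ of maximal height. It is the highest weight of a composition factor, so it is linked to $\lambda$. In particular $|\Phi_\mu|=|\Phi_\lambda|$. By Theorem 4.2 and (1),
$$\mathcal C(\xi_\mu)\subseteq V(M)\subseteq V(\nabla(\lambda)).$$

Since $p$ is not special, $[\xi_\mu,e_\alpha]=0$ exactly when $\alpha\in\Phi_\mu$. Hence $\dim\mathcal C(\xi_\mu)\ge|\Phi|-|\Phi_\lambda|$. By Theorem 0, $V(\nabla(\lambda))$ is irreducible of dimension $|\Phi|-|\Phi_\lambda|$. Both inclusions are therefore equalities. ∎

Taking $M=L(\lambda)$ gives the uniform formula
$$V(L(\lambda))=V(\nabla(\lambda))=\mathcal C(\xi_\lambda)\qquad(p\text{ not special}).\tag{4}$$

## 5. Special primes

In this section $p$ is special, so $d_\beta=p$ for every long root $\beta$. The element $\xi_\lambda$ now commutes with all long root vectors, and its orbit can be too small. We add a nilpotent part to it.

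**Proposition 5.1.** *If $\lambda=\sum_{\alpha_i\ \mathrm{short}}a_i\varpi_i$ with $0\le a_i<p$, then $V(L(\lambda))=V(\nabla(\lambda))$.*

*Proof.* We use Bourbaki's numbering and coordinates. In type $B_n$, the weight $\lambda$ is zero or minuscule, so $L(\lambda)=\nabla(\lambda)$. In types $C_n$, $F_4$ and $G_2$, let $\beta$ be the long simple root $\alpha_n$, $\alpha_1$ and $\alpha_2$ respectively. Put
$$\xi=\xi_\lambda,\qquad \eta=\xi+e_\beta,\qquad M=L(\lambda)^\lambda.$$

*Step 1: $\mathcal C(\eta)\subseteq V(M)$.* Grade $\hat{\mathfrak g}$ and $M$ by giving $\beta$ degree $0$ and the other simple roots degree $1$. Since $\langle\lambda,\beta^\vee\rangle=0$, no $\lambda-j\beta$ with $j>0$ is a weight of $M$. So the top component of $M$ is the line $M_\lambda$.

The central element $x=\zeta(\eta)+\Omega$ has degree zero and annihilates $M$. Since $d_\beta=0$ in $k$, we have $x_0=f+e_\beta^p$, with $f$ as in (3).

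We have $\xi(\beta)=0$, and over $\mathbb Z$ there is a polynomial identity
$$q[\mu+s\beta;\gamma+s\beta]=q[\mu;\gamma]+d_\beta\big(s\langle\mu,\beta^\vee\rangle+s^2\big).$$
By (3), $f$ is therefore invariant under translation along the line $k\hat\beta$. Equivalently, $f\in U(\mathfrak t')$, where $\mathfrak t'=\ker(d\hat\beta)\subset\hat{\mathfrak t}$.

The subalgebra $\mathfrak a=\mathfrak t'\oplus ke_\beta$ is abelian. The element $x_0\in U(\mathfrak a)$ is nonzero and lies in the square of the maximal ideal annihilating $M_\lambda$. Lemma 2.3 and Proposition 4.1 give $\mathcal C(\eta)\subseteq V(M)$.

*Step 2: a dimension estimate.* By (1) and Theorem 0, it remains to prove that
$$\dim[\hat{\mathfrak g},\eta]\ge|\Phi|-|\Phi_\lambda|.$$
Let $\Psi=\{\alpha\in\Phi:\xi(\alpha)=0\}$. This is the union of $\Phi_\lambda$ and the set of long roots. Put
$$m=\#\{\text{long roots outside }\Phi_\lambda\},\qquad m'=\#\{\alpha\in\Psi:(\alpha,\beta)<0\}.$$

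The nilpotent operator $\operatorname{ad}e_\beta$ commutes with $\operatorname{ad}\xi$. So $\operatorname{ad}\eta$ is invertible on the sum of the eigenspaces of $\operatorname{ad}\xi$ with nonzero eigenvalue. That sum has dimension $|\Phi|-|\Phi_\lambda|-m$.

On the zero eigenspace, $\operatorname{ad}\eta=\operatorname{ad}e_\beta$. Its image there contains $e_\beta$ and the nonzero vector $[e_\beta,e_{-\beta}]$. It also contains $[e_\beta,e_\alpha]=\pm e_{\alpha+\beta}$ for every $\alpha\in\Psi\smallsetminus\{-\beta\}$ with $(\alpha,\beta)<0$. The structure constant is $\pm1$ because $\beta-\alpha$ is longer than $\beta$, and so is not a root. These $m'+1$ vectors are linearly independent. It therefore suffices to check that $m=m'+1$.

*Step 3: the count.*

**Type $C_n$.** Write $\lambda+\rho=\sum x_i\epsilon_i$, so that $x_n=1$. Let $b$ be the number of odd $x_i$. The long roots outside $\Phi_\lambda$ are the $\pm2\epsilon_i$ with $x_i$ odd, so $m=2b$. The roots counted by $m'$ are $-2\epsilon_n$ and the $-\epsilon_n\pm\epsilon_i$ with $i<n$ and $x_i$ odd. So $m'=2b-1$.

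**Type $G_2$.** Here $\lambda=a\varpi_1$. The numbers $\langle\lambda+\rho,\alpha^\vee\rangle$ are $1,a+2,a+3$ for the long positive roots, and $a+1,a+4,2a+5$ for the short ones. For $a=0,1$, the set $\Psi$ consists of the long roots, and $(m,m')=(4,3)$. For $a=2$, we have $\Psi=\Phi$ and $(m,m')=(6,5)$.

**Type $F_4$.** The long roots are $\pm\epsilon_i\pm\epsilon_j$. The short roots form three sets of eight. One is $R_0=\{\pm\epsilon_i\}$. The others, $R_+$ and $R_-$, consist of the vectors $\frac12(\pm1,\pm1,\pm1,\pm1)$ with an even or odd number of minus signs. The root $\beta=\epsilon_2-\epsilon_3$ has negative inner product with nine long roots, and with two roots in each of these three sets. This gives:

| $\lambda$ | $\lambda+\rho$ | short roots in $\Phi_\lambda$ | $m$ | $m'$ |
|---|---|---|---|---|
| $0$ | $\frac12(11,5,3,1)$ | $R_+$ | 12 | 11 |
| $\varpi_4$ | $\frac12(13,5,3,1)$ | $R_-$ | 12 | 11 |
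| $\varpi_3$ | $(7,3,2,1)$ | $R_0$ | 12 | 11 |
| $\varpi_3+\varpi_4$ | $(8,3,2,1)$ | all | 16 | 15 |

In every case $m=m'+1$. ∎

**Proof of Theorem C.** Steinberg's tensor product theorem and its refinement for special primes [St, Theorem 11.1] give
$$L(\lambda)\cong L(\lambda_s)\otimes\tau^*L_{G'}(\lambda')\otimes L(\nu)^{[1]}.$$
The Lie algebra acts trivially on the Frobenius twist $L(\nu)^{[1]}$. By the definition of support varieties,
$$V(\tau^*N)=\{e\in\mathfrak g:e^{[p]}=0,\ d\tau(e)\in V(N)\}$$
for every nonzero $G'$-module $N$. Apply Proposition 5.1 to $(G,\lambda_s)$ and to $(G',\lambda')$, and intersect the supports of the factors. ∎

## 6. Consequences

We first return to tensor products.

**Corollary 6.1.** *Suppose that $p$ is not special. Let $\lambda_1,\dots,\lambda_r\in X^+$ and put $Y=\bigcap_iV(\nabla(\lambda_i))$.*

1. *The modules $\bigotimes_iL(\lambda_i)$ and $\bigotimes_i\Delta(\lambda_i)$ both have support variety $Y$.*
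2. *Each has an indecomposable summand outside $\mathcal I_e$ if and only if $e\in Y$.*
3. *If $Y$ is irreducible, each has an indecomposable summand with support exactly $Y$.*

*Proof.* Part 1 follows from Theorem B and the tensor product formula. Parts 2 and 3 follow because the support of a direct sum is the union of the supports of its summands. ∎

For $p>h$ and $p$-regular weights, the summands in part 3 are Gruber's regular summands, which include the generic direct summands of [Gr2]. The corollary extends their existence to singular weights and small primes. It makes no uniqueness claim. For $SL_n$, the variety $Y$ is always irreducible, because the dominance order on partitions is a lattice.

For $SL_n$, Theorem A has an elementary formulation.

**Corollary 6.2.** *Let $G=SL_n$, let $p$ be any prime, and let $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$. Arrange the numbers*
$$\#\{i:\lambda_i-i\equiv a \bmod p\},\qquad a\in\mathbb Z/p,$$
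*into a partition, and let $\pi$ be its transpose. A matrix $e\ne0$ with $e^p=0$ acts on $L(\lambda)$ with all Jordan blocks of size $p$ if and only if the Jordan type of $e$ is not dominated by $\pi$.*

*Proof.* Every prime is good. The displayed numbers are the block sizes of a Levi subgroup with root system conjugate to $\Phi_\lambda$. Hence $G\cdot\mathfrak u_J$ is the closure of the nilpotent orbit of type $\pi$. Apply Theorem A. ∎

Finally, Sobaje [So, Theorem 3.2] expressed the supports of simple modules over higher Frobenius kernels $G_r$ in terms of the varieties $V(L(\mu))$. He proved the formula below with $V(L(\lambda^{(i)}))$ in place of $V(\nabla(\lambda^{(i)}))$. Theorem A makes it explicit under a cubic bound on $p$.

**Corollary 6.3.** *Let $G=SL_n$ with $p>n^3/4$, or $G=Sp_{2n}$ with $p>n^3$. Write $\lambda=\sum_i p^i\lambda^{(i)}$ with each $\lambda^{(i)}$ restricted. In the coordinates of [So], the support variety of $L(\lambda)$ over $G_r$ is*
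$$\big\{(e_0,\dots,e_{r-1})\in\mathfrak g^r:\ [e_i,e_j]=0\text{ and } e_{r-1-i}\in V(\nabla(\lambda^{(i)}))\text{ for all }i,j\big\}.$$
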